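\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{observ}{Observation}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{property}{Property}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diam}{\operatorname{diam}}

\title{The chromatic number of an arbitrarily thin\\ plane layer is 7}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hadwiger--Nelson problem for the layer $\R^2\times[0,\varepsilon]$, with the single forbidden distance 1 and no assumption on the color classes. We prove that at least 7 colors are needed for every $\varepsilon>0$, so that the chromatic number is exactly 7 when $\varepsilon<\sqrt{3/7}$. This strengthens the Euclidean case of Voronov's theorem on an interval of forbidden distances and answers his question about layers. The same method shows that the chromatic number of three-dimensional space is at least 9.
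\end{abstract}

\section{Introduction}

For $X\subset\R^n$ and $\mathcal D\subset\R_+$, let $\chi_{\mathcal D}(X)$ be the least number of colors in a coloring of $X$ in which no two points of the same color have their Euclidean distance in $\mathcal D$. If $\mathcal D=\{1\}$, we call such a coloring \emph{proper} and write $\chi(X)$. The Hadwiger--Nelson problem asks for $\chi(\R^2)$. De Grey \cite{deGrey} raised the lower bound to 5, and after the recent work of OpenAI \cite{OpenAI} the known range is
\[
6\le\chi(\R^2)\le7.
\]

The value 7 has been reached under additional conditions. Confirming a conjecture of Exoo \cite{Exoo}, Voronov \cite{Voronov} proved, for the Euclidean norm and for every other norm, that
\begin{equation}\label{eq:interval}
\chi_{[1-\varepsilon,1+\varepsilon]}(\R^2)\ge7,\qquad \varepsilon>0.
\end{equation}
Sokolov and Voronov \cite{SV} obtained the same bound for proper colorings with polygonal regions.

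Between $\chi(\R^2)$ and the interval problem lies the problem of coloring a thin layer. A coloring of the plane that avoids the distances in $[1-\varepsilon,1]$ extends, constantly on vertical segments, to a proper coloring of the layer of thickness $\sqrt\varepsilon$. Hence, for $0<\varepsilon<1$,
\begin{equation}\label{eq:chain}
\chi(\R^2)\le\chi\bigl(\R^2\times[0,\sqrt\varepsilon]\bigr)\le\chi_{[1-\varepsilon,1+\varepsilon]}(\R^2).
\end{equation}
Kanel-Belov, Voronov and Cherkashin \cite{KVC} showed that $5\le\chi(\R^2\times[0,\varepsilon])\le7$ for $0<\varepsilon<\sqrt{3/7}$, and that $\chi(\R^2\times[0,\varepsilon]^2)\ge6$. Both lower bounds now follow from \cite{OpenAI}. Voronov \cite[Question 7.2]{Voronov} asked whether there is a fixed $d$ such that $\chi(\R^2\times[0,\varepsilon]^d)=7$ for all small $\varepsilon$. Our main result is that $d=1$ suffices.

\begin{theorem}\label{thm:main}
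For every $\varepsilon>0$,
\[
\chi(\R^2\times[0,\varepsilon])\ge7.
\]
\end{theorem}

By \eqref{eq:chain}, this contains the Euclidean case of \eqref{eq:interval}. Other norms are not treated here. The hexagonal 7-coloring with tiles of diameter slightly above $2/\sqrt7$ gives the matching upper bound.

\begin{corr}
If $d\ge1$ and $0<\varepsilon<\sqrt{3/(7d)}$, then $\chi(\R^2\times[0,\varepsilon]^d)=7$.
\end{corr}

The proof begins by replacing an arbitrary coloring with one that can be studied topologically.

\begin{theorem}\label{thm:open}
Let $\Omega=\R^2\times I$, where $I$ is an open interval, possibly $\R$. If $\Omega$ has a proper $k$-coloring, then there are $k$ disjoint open subsets of $\Omega$ whose union is dense and none of which contains two points at distance 1.
\end{theorem}

This also has a consequence for the whole space. Nechushtan \cite{Nechushtan} proved that $\chi(\R^3)\ge6$. Koshelev, Kupavskii and Voronov \cite{KKV} showed that $\chi(\R^3)$ equals the measurable chromatic number, as Davies \cite{Davies} had done in higher dimensions, and deduced $\chi(\R^3)\ge7$. Together with the measurable bound of \cite{eight}, their theorem gives $\chi(\R^3)\ge8$.

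\begin{theorem}\label{thm:space}
$\chi(\R^3)\ge9$.
\end{theorem}

Apart from textbook facts, we use one external result, the rigidity theorem of \cite{OpenAI}, stated below as Theorem~\ref{thm:rigidity}. It serves only to pass from arbitrary colorings to measurable ones. The geometric argument follows the plan of \cite{Voronov}: trichromatic points, the ``bicycle'', and three boundaries between the same pair of colors. In our setting the closure of a color class may realize the distance 1, and a single trichromatic point need not exclude its colors from any open set. We therefore work with trichromatic \emph{continua}. The third dimension is what forces them to exist.

\section{Preliminaries}

Throughout, $\Omega=\R^2\times I$ is as in Theorem~\ref{thm:open}, and the third coordinate is called the height. We write $B(x,r)$ and $S(x,r)$ for the open ball and the sphere in $\R^3$, and omit $r$ when $r=1$. A \emph{continuum} is a compact connected set with more than one point. The empty set counts as zero-dimensional, and homology has integer coefficients. We need three standard facts.

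\begin{property}\label{pr:three}
At most two points of $\R^3$ are at distance 1 from each of three given distinct points. In particular, the distances between points of two infinite sets cannot all equal 1.
\end{property}

\begin{property}[{\cite[Chapter 1]{Engelking}}]\label{pr:dim}
A locally compact subset of a manifold is zero-dimensional if and only if it contains no continuum. A finite union of closed zero-dimensional sets is zero-dimensional.
\end{property}

\begin{property}\label{pr:dual}
Let $V$ be a connected orientable 3-manifold without boundary, and let $Z\subset V$ be closed and zero-dimensional. Then $V\setminus Z$ is connected and dense, and $H_1(V\setminus Z)\to H_1(V)$ is an isomorphism.
\end{property}

The last fact is Alexander duality \cite[VIII.7]{Dold}: $H_j(V,V\setminus Z)\cong\check H_c^{3-j}(Z)=0$ for $j\le2$. Applied to small balls, it shows that a path with ends outside $Z$ can be approximated by paths with the same ends that avoid $Z$.

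\begin{defin}
An \textbf{open coloring} of $\Omega$ is a family of sets $U_1,\dots,U_k$ as in the conclusion of Theorem~\ref{thm:open}. Let $F_i$ be the closure of $U_i$ in $\Omega$, and put $F_T=\bigcap_{i\in T}F_i$. The colors of a point $x$ are the elements of its \textbf{multicolor} $C(x)=\{i:x\in F_i\}$. A point with exactly one color is \textbf{regular}.
\end{defin}

Every point of $\Omega$ has a color. The regular points form a dense open set containing all the $U_i$, and the color is locally constant on this set. In particular, any finite subset of $\Omega$ becomes regular after a suitable arbitrarily small translation. For the rest of this section we fix an open coloring.

\begin{observ}\label{obs:regular}
If $p$ is regular of color $i$, then $S(p)\cap F_i=\emptyset$.
\end{observ}

\begin{proof}
The point $p$ is interior to $F_i$. If $q\in S(p)\cap F_i$, a small translation of the pair moves $q$ into $U_i$ and keeps $p$ in $F_i$. A second one moves $p$ into $U_i$ and keeps $q$ there, which is impossible.
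\end{proof}

Versions of the next lemma appear in \cite{SV} and \cite{OpenAI}.

\begin{lemma}\label{lem:straddle}
If a connected set $\Gamma\subset F_i$ has a point at distance less than 1 from $y$ and a point at distance greater than 1 from $y$, then $y\notin F_i$. In particular, every connected subset of $F_i$ has diameter at most 1.
\end{lemma}

\begin{proof}
Every point near $y$ is at distance exactly 1 from some point of $\Gamma$, so it is not in $U_i$. For the second assertion take $y\in\Gamma$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $\Gamma,\Gamma'\subset F_i$ be continua. If some distance between a point of $\Gamma$ and a point of $\Gamma'$ is less than 1, then all such distances are at most 1.
\end{lemma}

\begin{proof}
Suppose that $\|p-q\|<1<\|p'-q'\|$ with $p,p'\in\Gamma$ and $q,q'\in\Gamma'$. Take any $u\in\Gamma$ near $p$ and any $v\in\Gamma'$ near $q'$. By Lemma~\ref{lem:straddle}, $\|u-q\|<1$ implies $\|u-v\|\le1$, while $\|p'-v\|>1$ implies $\|u-v\|\ge1$. There are infinitely many choices of both $u$ and $v$, contrary to Property~\ref{pr:three}.
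\end{proof}

A continuum excludes its colors from a whole round sphere, up to two points.

\begin{lemma}\label{lem:sphere}
Let $T$ be a set of colors, and let $x$ belong to a continuum in $F_T$. There are spheres $S(c,\rho)$, with $\rho<1$ and $(c,\rho)$ arbitrarily close to $(x,1)$, on which at most two points have a color from $T$. In particular, each point of $S(x)\cap\Omega$ is a limit of points having no color from $T$.
\end{lemma}

\begin{proof}
Take distinct points $x_1,x_2,x_3$ of the continuum near $x$. Let $c$ be their centroid, and put $\rho^2=1-\frac13\sum\|x_j-c\|^2$. For $y\in S(c,\rho)$ we have
\[
\tfrac13\sum\|y-x_j\|^2=\|y-c\|^2+\tfrac13\sum\|x_j-c\|^2=1.
\]
Thus either Lemma~\ref{lem:straddle} applies to $y$, or all three distances equal 1. The latter happens for at most two points.
\end{proof}

We call these the \emph{free spheres} of $x$, and their points with a color from $T$ \emph{exceptional}.

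\begin{defin}
A \textbf{seam of type} $T$, where $|T|=3$, is a continuum contained in $F_T$.
\end{defin}

\begin{prop}\label{prop:complement}
If $k=6$ and the points $u,v$ lie on seams of disjoint types, then $\|u-v\|\ge2$.
\end{prop}

\begin{proof}
Otherwise, replacing $v$ by a nearby point of its seam if necessary, we have $0<\|u-v\|<2$. The spheres $S(u)$ and $S(v)$ cross along a circle centered in $\Omega$. This circle has a horizontal diameter, so it meets $\Omega$. Sufficiently close free spheres of $u$ and $v$ therefore share infinitely many points of $\Omega$, and at most four of these have a color.
\end{proof}

To find seams, we use the classical observation that a minimal separator is a Cantor manifold.

\begin{lemma}\label{lem:separator}
Suppose that in some orthonormal coordinates $\Omega$ contains the set
\[
V=\{x:\ |x_1|<a,\ |x_2|<a,\ |x_3-g(x_1,x_2)|<\delta\},
\]
where $a>1/2$, $\delta>0$ and $g$ is continuous. Then there is a relatively closed set $M\subset V$ such that
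\begin{enumerate}
\item[(a)] $\diam M\ge2a$;
\item[(b)] if $M$ is a finite union of relatively closed sets with zero-dimensional pairwise intersections, then one of these sets equals $M$;
\item[(c)] $M$ contains a seam.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $b\in(1/2,a)$ and points $p^+,p^-\in V$ with $x_1>b$ and $x_1<-b$, respectively. A connected set of regular points is monochromatic, so its diameter is at most 1. Hence every path from $p^-$ to $p^+$ in $V$ meets the closed set of non-regular points with $|x_1|\le b$. By Zorn's lemma and compactness of paths, this set has a minimal relatively closed subset $M$ meeting all such paths. The set $M$ meets every curve $x_2=\mathrm{const}$, $x_3=g(x_1,x_2)$ in $V$, which gives (a).

By induction and Property~\ref{pr:dim}, it suffices to prove (b) for $M=M_1\cup M_2$. Property~\ref{pr:dual} gives $H_1(V\setminus(M_1\cap M_2))=0$. By the Mayer--Vietoris sequence, the map
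\[
H_0(V\setminus M)\longrightarrow H_0(V\setminus M_1)\oplus H_0(V\setminus M_2)
\]
is injective. If both $M_j$ were proper subsets of $M$, then by minimality it would send the nonzero class $[p^+]-[p^-]$ to zero.

By (b), $M$ is connected. It is covered by the sets $M\cap F_i\cap F_j$, $i<j$. If $M$ contained no seam, their pairwise intersections would be zero-dimensional. Then $M$ would lie in one $F_i$, contrary to (a) and Lemma~\ref{lem:straddle}.
\end{proof}

\begin{prop}\label{prop:adjacent}
Every open horizontal layer in $\Omega$ contains points $x,y$ with $\|x-y\|<1$ that lie on seams whose types have exactly two colors in common.
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:separator} inside the layer with $a=2$, and let $\Gamma\subset M$ be a seam of type $T$. By Lemma~\ref{lem:straddle}, and since the points of $M$ are non-regular, $M$ is the union of the closed sets
\begin{align*}
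M_1&=\{p\in M:\ |C(p)\cap T|\ge2\ \text{ and }\ \max_{q\in\Gamma}\|p-q\|\le1\},\\
M_2&=\{p\in M:\ C(p)\not\subset T\ \text{ or }\ \min_{q\in\Gamma}\|p-q\|\ge1\}.
\end{align*}
Here $\Gamma\subset M_1$, and $M_1\ne M$ because $\diam M_1\le2$. If $M_1\cap M_2$ were zero-dimensional, we would get $M_2=M$ and hence $\Gamma\subset M_1\cap M_2$, a contradiction.

Apart from at most two points, $M_1\cap M_2$ is covered by the sets $M_1\cap F_{T'}$ with $|T'|=3$ and $|T\cap T'|=2$. By Property~\ref{pr:dim}, one of them contains a continuum $\Gamma'$. All distances between $\Gamma$ and $\Gamma'$ are at most 1, and by Property~\ref{pr:three} some are smaller.
\end{proof}

\section{From arbitrary colorings to open colorings}

Identify $\R^2$ with $\mathbb C$. Let $\A\subset\mathbb C$ be the field of algebraic numbers, and let $\widehat\A$ be the compact group of characters of its discrete additive group. The rotations $z\mapsto uz$, where $u\in\A$ and $|u|=1$, act on $\widehat\A$. Let $\mathcal C\subset\widehat\A$ be the Borel set of characters $z\mapsto e^{\mathrm i\,\xi\cdot z}$, $\xi\in\R^2$.

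\begin{theorem}[{\cite[Theorem 2.3]{OpenAI}}]\label{thm:rigidity}
If a Borel probability measure $\nu$ on $\widehat\A$ is invariant under these rotations and $\nu(\mathcal C)=0$, then $\nu$ is the Haar measure.
\end{theorem}

Let $\sigma$ be the uniform probability measure on the unit sphere of $\R^3$. Call a measurable set $A\subset\Omega$ \emph{weakly independent} if $\sigma*\mathbf1_A=0$ almost everywhere on $A$.

\begin{prop}\label{prop:transfer}
If $\Omega$ has a proper $k$-coloring, then $k$ weakly independent sets cover almost all of $\Omega$.
\end{prop}

For $\Omega=\R^3$ this is proved in \cite{KKV}. The first half of the proof below is the argument of \cite{OpenAI}, run for countably many planes at once. A layer has no vertical translations, so we then treat the height by a weak limit.

\begin{proof}
Let $H=I\cap\mathbb Q$. The solvable group of maps $z\mapsto uz+a$, where $u,a\in\A$ and $|u|=1$, acts on the nonempty compact space of proper $k$-colorings of $\A\times H$. By amenability it preserves a probability measure $\mu$. Let $\mathsf T_z$, $z\in\A$, be the translation operators on $L^2(\mu)$. Let $f_{i,h}$ be the indicator of the event that $(0,h)$ has color $i$. This function is invariant under rotations.

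Let $\mathcal H$ be the closed subspace of those $v$ for which $\|\mathsf T_zv-v\|_2\to0$ as $|z|\to0$, and let $P$ be the orthogonal projection onto it. The subspace is invariant under translations and rotations, so $P$ commutes with them. It also contains the constants and is closed under conjugation and under $v\mapsto|v|$, so $P$ is a conditional expectation. Hence $Pf_{i,h}\ge0$ and $\sum_iPf_{i,h}=1$.

By dominated convergence, $\mathcal H$ contains every vector whose spectral measure is concentrated on $\mathcal C$. So the spectral measure of a vector $w\perp\mathcal H$ vanishes on $\mathcal C$. If $w$ is also rotation invariant, Theorem~\ref{thm:rigidity} gives $\langle\mathsf T_zw,w\rangle=0$ for $z\ne0$. On real vectors of this kind the form $\langle\mathsf T_zw,w'\rangle$ is symmetric, because $z\mapsto-z$ is a rotation, and therefore it vanishes identically. Put $r(t)=\sqrt{1-t^2}$. It follows that
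\[
\langle\mathsf T_zPf_{i,h},Pf_{i,h'}\rangle=\langle\mathsf T_zf_{i,h},f_{i,h'}\rangle=0
\qquad\text{if } |h-h'|<1,\ z\in\A,\ |z|=r(h-h').
\]
These $z$ are dense in their circle.

Extend $z\mapsto\mathsf T_zPf_{i,h}$ to $\R^2$ by continuity, choose jointly measurable versions, and evaluate them at a $\mu$-typical coloring. By Fubini's theorem we obtain measurable functions $g_{i,h}:\R^2\to[0,1]$, $h\in H$, such that almost everywhere
\begin{equation}\label{eq:planes}
\sum_i g_{i,h}=1,\qquad g_{i,h}\cdot\bigl(\sigma_{r(h-h')}*g_{i,h'}\bigr)=0\quad(|h-h'|<1).
\end{equation}
Here $\sigma_r$ is the uniform probability measure on the circle of radius $r$.

Choose step functions $h_n:I\to H$ with $|h_n(t)-t|\le1/n$, and put $g_i^n(z,t)=g_{i,h_n(t)}(z)$. Along a subsequence, $g_i^n\to g_i$ weak-$*$ in $L^\infty(\Omega)$, where $g_i\ge0$ and $\sum g_i=1$. Fix $i$ and a bounded box $Q\subset\Omega$, and put $v_n=\mathbf1_Qg_i^n$ and $v=\mathbf1_Qg_i$. The height of a $\sigma$-random point is uniform on $[-1,1]$, so
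\[
\langle v_n,\sigma*v_n\rangle=\frac12\iint_{|t-t'|<1}\bigl\langle v_n(\cdot,t),\ \sigma_{r(t-t')}*v_n(\cdot,t')\bigr\rangle\,dt\,dt'.
\]
By \eqref{eq:planes}, for fixed $t,t'$ and large $n$ the integrand becomes zero if the radius is replaced by $r(h_n(t)-h_n(t'))$. Convolution with $\sigma_r$ is continuous in $r>0$ in the operator norm of $L^2(\R^2)$, since its multiplier is $J_0(r|\xi|)$ and the Bessel function $J_0$ is continuous and vanishes at infinity. By dominated convergence, $\langle v_n,\sigma*v_n\rangle\to0$.

Finally, $\widehat\sigma(\xi)=\sin|\xi|/|\xi|$ vanishes at infinity, so convolution with $\sigma$ is compact as an operator from $L^2(Q)$ to $L^2(Q)$. Thus $\langle v,\sigma*v\rangle=0$, and the sets $\{g_i>0\}$ are as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
Let $A_1,\dots,A_k$ be given by Proposition~\ref{prop:transfer}. Increasing countable unions preserve weak independence. By exhaustion we may therefore enlarge each $A_i$, allowing overlaps, to a weakly independent set that is maximal up to null sets. Put $\varphi_i=\sigma*\mathbf1_{A_i}$. Then
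\begin{equation}\label{eq:maximal}
A_i=\{x\in\Omega:\varphi_i(x)=0\}\quad\text{up to a null set},
\end{equation}
because any measurable part of the right side with diameter less than 1 can be added to $A_i$.

Let $A_i^*\subset\Omega$ be the set of density points of $A_i$. As in Falconer's argument \cite{Falconer}, it contains no two points $x,y$ at distance 1. Indeed, for small $r$ and all unit vectors $u$ within $r$ of $y-x$, the set $A_i\cap(A_i-u)\cap B(x,r)$ would have positive measure. We show that every open box in $\Omega$ contains an interior point of some $A_i^*$.

Since $|\widehat\sigma(\xi)|\le1/|\xi|$, the functions $\varphi_i$ belong to the Sobolev space $W^{1,2}_{\rm loc}$. So they have versions that are continuous on almost every line parallel to the first axis. On almost every such line in $\Omega$, their zero sets are closed and cover almost all points, hence all points. By Baire's theorem, one of these zero sets contains an interval with rational ends inside the box. There are countably many choices of the color and the interval. We thus find $i$, an open interval $J$ and a set $Y\subset\R^2$ of positive measure such that $J\times Y$ lies in the box and, up to a null set, in $A_i$. Keeping only the density points of $Y$, we have $J\times Y\subset A_i^*$.

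Let $N$ be the set of $y\in\R^3$ for which some segment $J\times\{p'\}$, $p'\in Y$, has points both strictly inside and strictly outside $S(y)$. It is open and disjoint from $A_i^*$. Fix $x=(s,p)\in J\times Y$. We claim that every $y=(s',q)\in S(x)$ lies in $N$. If $s'\ne s$, the segment through $x$ shows this. If $s'=s$, that segment has a point at distance greater than 1 from $y$, and so do all nearby segments. Since $p$ is a density point of $Y$, there are $p'\in Y$ arbitrarily close to $p$ with $\|p'-q\|<1$. The claim follows.

By compactness, $S(x')\subset N$ for all $x'$ near $x$. Thus $\varphi_i=0$ almost everywhere near $x$, and by \eqref{eq:maximal} the point $x$ is interior to $A_i^*$. It remains to take
\[
U_i=\operatorname{int}A_i^*\setminus\bigcup_{j<i}\overline{\operatorname{int}A_j^*}.\qedhere
\]
\end{proof}

\section{Regions colored in three colors}\label{sec:index}

In Sections~\ref{sec:index}--\ref{sec:band} we fix an open coloring of $\Omega=\R^2\times(-\varepsilon,\varepsilon)$ in 6 colors, where $\varepsilon<1/100$, and put $\Omega_0=\R^2\times(-\varepsilon/3,\varepsilon/3)$.

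Let $W^*$ be the set of points of $\Omega$ that have none of the colors $1,2,3$ and are at distance 1 from another such point. It is open. The set $Z=W^*\cap F_{\{4,5,6\}}$ is zero-dimensional, since by Lemma~\ref{lem:sphere} a continuum in $Z$ would produce a point with no color.

For a set $A$, write $d_A=\min\{1,\operatorname{dist}(\cdot,A)\}$. On $W^*\setminus Z$ the vector $(d_{F_4},d_{F_5},d_{F_6})$ is nonzero and has a zero coordinate. Dividing it by the sum of its coordinates gives a continuous map to the boundary of a triangle. Identifying this boundary with a circle, we obtain $f:W^*\setminus Z\to\R/\Z$ such that
\[
p\in F_i\iff f(p)\in\Delta_i,\qquad
\Delta_5=[-\tfrac13,0],\quad\Delta_6=[0,\tfrac13],\quad\Delta_4=[\tfrac13,\tfrac23].
\]
Let $W\subset W^*$ be connected and open, let $\widetilde W$ be its universal cover, and let $\widetilde Z$ be the preimage of $Z$. By Property~\ref{pr:dual}, $H_1(\widetilde W\setminus\widetilde Z)=0$. Hence $f$ lifts to a continuous function $\theta:\widetilde W\setminus\widetilde Z\to\R$.

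\begin{defin}
A \textbf{needle} is an ordered pair $(p,q)$ of points of $\widetilde W$ whose projections are at distance 1. It is \textbf{good} if at least one of the projections is regular. The \textbf{index} of a good needle is
\[
\ind(p,q)=\lfloor\theta(q)-\theta(p)\rfloor.
\]
\end{defin}

By Observation~\ref{obs:regular}, the ends of a good needle have no common color. So they lie outside $\widetilde Z$, and $\theta(q)-\theta(p)\notin\Z$. Consequently,
\begin{equation}\label{eq:reverse}
\ind(q,p)=-1-\ind(p,q).
\end{equation}
The next statement takes the place of the comparison of complementary arcs in \cite{Voronov}.

\begin{prop}\label{prop:index}
The index extends to a locally constant function on the space of all needles, and the extension satisfies \eqref{eq:reverse}.
\end{prop}

\begin{proof}
Good needles are dense. It is therefore enough to show that good needles $(p,q)$ and $(p',q')$ sufficiently close to a given needle $(p_0,q_0)$ have the same index. We work in small balls around $p_0$ and $q_0$, identified with their projections.

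Fix distinct unit vectors $e_1,e_2$ close to $q_0-p_0$. Write $p'-p=v_1+v_2$, where $v_j\perp e_j$ and $\|v_j\|=O(\|p'-p\|)$, and put
\[
p_1=p+v_1,\quad q_1=p+\tfrac12v_1+\sqrt{1-\tfrac14\|v_1\|^2}\,e_1,\quad
q_2=p_1+\tfrac12v_2+\sqrt{1-\tfrac14\|v_2\|^2}\,e_2.
\]
In the sequence of needles
\[
(p,q),\ (p,q_1),\ (p_1,q_1),\ (p_1,q_2),\ (p',q_2),\ (p',q'),
\]
each is obtained from the previous one by a short rotation about their common end, within the chosen balls. A small translation makes all seven points regular and does not change the indices of the first and last needles. During a rotation about a regular end the needle stays good. The difference of the values of $\theta$ at its ends then varies continuously and is never an integer, so the index is preserved.
\end{proof}

\section{The bicycle in a layer}

We now adapt the bicycle argument of \cite{Voronov}, using the same motion of a unit segment.

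\begin{prop}\label{prop:bicycle}
If $u,v\in\Omega_0$ lie on seams of the same type, then $\|u-v\|\notin(1,2)$.
\end{prop}

\begin{proof}
Suppose that the type is $\{1,2,3\}$ and $1<\|u-v\|<2$. Consider the plane through $u,v$ that contains the horizontal direction orthogonal to $u-v$. The height of a unit vector parallel to it is less than $2\varepsilon/3$ in absolute value. So the unit circles about $u$ and $v$ in this plane lie in $\Omega$.

Take free spheres very close to $S(u)$ and $S(v)$, and cut them by a nearby plane that avoids their exceptional points. We obtain coplanar circles $O_1,O_2\subset W^*$, with centers $c_1,c_2$ close to $u,v$ and radii $\rho_1,\rho_2$ close to 1.

Since $1<\|u-v\|<2$, there is an arc $x(t)$, $0\le t\le1$, of $O_1$ along which the distance to $c_2$ strictly decreases from $1+\rho_2$ to $\rho_2$. It meets $O_2$ only at $x(1)$. Let $y(t),z(t)$ be the points of $O_2$ at distance 1 from $x(t)$. They depend continuously on $t$, and $y(0)=z(0)$. Move a unit segment as follows:
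\[
(x(1),y(1))\ \to\ (x(0),y(0))=(x(0),z(0))\ \to\ (x(1),z(1))\ \to\ (y(1),x(1)).
\]
In the last step both ends slide along the arc $y(1)x(1)z(1)$ of $O_2$.

Seen from $c_2$, the direction of $x(t)$ makes an acute angle with that of $c_1$, because $c_2$ is outside $O_1$. The directions of $y(t)$ and $z(t)$ make acute angles with that of $x(t)$, because $2\rho_2^2>1$. Hence the ends of the segment never visit the point of $O_2$ farthest from $c_1$. They stay in the union of the arc $x([0,1])$ and a proper arc of $O_2$, which is a tree.

Let $W$ be the component of $W^*$ containing this tree, and lift the tree to $\widetilde W$. We get a path of needles from some $(p,q)$ to $(q,p)$. Proposition~\ref{prop:index} gives $2\ind(p,q)=-1$, a contradiction.
\end{proof}

\section{Colorings of a spherical band}\label{sec:band}

The aim of this section is the following statement.

\begin{prop}\label{prop:band}
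Let $x\in\Omega_0$ lie on a seam of type $\{1,2,3\}$, and let $0<\eta<1$. Then $B(x,1+\eta)$ contains a seam of type $\{3,5,6\}$.
\end{prop}

The planar argument of \cite{Voronov} uses the fact that six arcs of diameter less than 1 cannot cover a unit circle. This fails for circles on a free sphere, whose radii are less than 1. We make up for it with unit segments joining different heights.

Consider two horizontal circles with a common axis, radii close to 1 and nearby heights. The distance between a point of one and a point of the other increases with their difference in longitude on $[0,\pi]$. It equals 1 at a unique value $\beta\in(0,\pi/2)$, which we call the \emph{step} between the circles. For the parallels at heights $z,z'$ on the unit sphere,
\[
\cos\beta=\frac{1/2-zz'}{\sqrt{(1-z^2)(1-z'^2)}},\qquad
\beta=\frac\pi3-\frac{z^2+z'^2-4zz'}{2\sqrt3}+O(z^4+z'^4).
\]
Let $\beta_0$ be the step for $(z,z')=(\tau,\tau)$ and $\beta_1$ the step for $(\tau,5\tau)$. Then $\beta_0+2\beta_1=\pi-5\tau^2/\sqrt3+O(\tau^4)$, so for small $\tau>0$
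\begin{equation}\label{eq:steps}
\beta_0+2\beta_1<\pi.
\end{equation}

Fix a small $t>0$. Choose a free sphere $S(c,\rho)$ so close to $S(x)$ that $\|c-x\|<\eta$ and \eqref{eq:steps} holds for its parallels with $\tau=t,6t,36t$. Here the height $z$ is measured from $c$. The three bands $\tau\le z\le5\tau$ of this sphere are disjoint, and we may assume that they lie in $\Omega_0$. One of them has no exceptional point and hence lies in $W^*$. Fix this band, and let $O$ and $O'$ be its lower and upper boundary circles. Put
\[
V=\{p\in B(c,\rho+\delta):\ \tau-\delta<z(p)<5\tau+\delta\},\qquad
W=\{p\in V:\ \|p-c\|>\rho-\delta\}.
\]
We take $\delta>0$ so small that $\rho+\delta<1$, $\overline V\subset\Omega_0$ and $W\subset W^*$. The set $V$ is convex, $\diam\overline V<2$, and $\overline V\subset B(x,1+\eta)$. The set $W$ is an open solid torus of revolution.

Call a needle $(p,q)$ in $\widetilde W$ \emph{forward} if the lifted longitude of $q$ exceeds that of $p$ by the step between their circles. Such a needle is specified by a longitude and two arbitrary points of a meridian section of $W$. So the forward needles form a connected set, and by Proposition~\ref{prop:index} they all have the same index $m$.

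Put
\[
K=\overline V\cap F_5\cap F_6,\qquad G=F_1\cup F_2\cup F_3\cup F_4.
\]
The set $K$ is compact, and $K\cap G\cap W=Z\cap W$. A \emph{circuit} is a loop in $W\setminus Z$ that goes once around the axis in the positive direction. By Property~\ref{pr:dual}, circuits exist and are all homologous in $W\setminus Z$.

For a clopen (relatively closed and open) set $L\subset K$, we count the crossings of $L$ by a circuit $\gamma$ as follows. Put $R=G\cup(K\setminus L)$. Cover $\gamma^{-1}(L)$ by finitely many disjoint parameter intervals whose images miss $R$ and whose ends are mapped outside $L$. These ends are regular of color 5 or 6. Let $n(L)$ be the number of intervals leading from color 5 to color 6, minus the number leading from 6 to 5. This number is additive in $L$.

To see that it is a homological invariant, consider on $V$ the complex function
\[
\psi_L=d_R-d_L+\mathrm i\,d_R\,(d_{F_5}-d_{F_6}).
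\]
It is zero on $L\cap G$, positive on $L\setminus G$ and negative on $R\setminus L$. At any other point its imaginary part is negative if the color is 5 and positive if the color is 6. Hence $n(L)$ is the winding number of $\psi_L\circ\gamma$ about zero. In particular, it depends neither on the intervals nor on the circuit.

\begin{defin}
A clopen set $L\subset K$ is \textbf{negligible} if $n$ vanishes on all its clopen subsets. A connected component of $K$ is \textbf{essential} if it lies in no negligible set.
\end{defin}

\begin{lemma}\label{lem:essential}
\begin{enumerate}
\item[(a)] If $n(L)\ne0$, then $L$ contains an essential component.
\item[(b)] An essential component meets every horizontal circle in $W$ centered on the axis.
\item[(c)] An essential component contains a seam of type $\{i,5,6\}$ for some $i\in\{1,2,3\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise the compact set $L$ is covered by finitely many negligible sets, and additivity gives $n(L)=0$.

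For the other parts, recall that a component $\Lambda$ of $K$ is the intersection of the clopen sets containing it. So a compact set disjoint from $\Lambda$ is disjoint from some clopen $L\supset\Lambda$.

(b) If a circle misses $\Lambda$, it misses such an $L$, and so does a nearby circuit. Then $L$ is negligible.

(c) Suppose that $\Lambda\cap G$ is zero-dimensional. By Property~\ref{pr:dual}, a circuit bounds a singular chain with compact support $Y\subset V\setminus(\Lambda\cap G)$. Choose a clopen $L\supset\Lambda$ disjoint from $Y\cap G$. For every clopen $L'\subset L$ the function $\psi_{L'}$ has no zero on $Y$, so $n(L')=0$. Thus $\Lambda$ is not essential.

By Property~\ref{pr:dim}, an essential component therefore contains a seam of type $\{i,5,6\}$ with $i\le4$. This seam lies in $B(x,2)$, so Proposition~\ref{prop:complement} excludes $i=4$.
\end{proof}

\begin{lemma}\label{lem:ball}
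If $s\in W$ is regular of color 5 or 6, then $B(s)$ contains an essential component.
\end{lemma}

\begin{proof}
The sphere $S(s)$ misses $K$, so $L=K\cap B(s)$ is clopen in $K$. Let $p^-,p^+$ be the two points of $O\cap S(s)$, named and lifted so that $(p^-,s)$ and $(s,p^+)$ are forward needles. The short closed arc of $O$ between them misses $K\setminus L$, and the long one misses $L$. Approximating both arcs by paths in $W\setminus Z$, we get a circuit with the same properties.

Along this circuit, $\theta$ is an integer exactly at the points of $K$, and a crossing from color 5 to color 6 increases $\lfloor\theta\rfloor$ by 1. Hence
\[
n(L)=\lfloor\theta(p^+)\rfloor-\lfloor\theta(p^-)\rfloor.
\]
Let $i$ be the color of $s$. The lift of $\Delta_i$ containing $\theta(s)$ has an integer endpoint $j$. Since $f(p^\pm)\notin\Delta_i$, replacing $\theta(s)$ by $j$ does not change the two indices:
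\[
\lfloor\theta(p^+)-j\rfloor=\lfloor j-\theta(p^-)\rfloor=m.
\]
As $\theta(p^-)\notin\Z$, we get $n(L)=(j+m)-(j-m-1)=2m+1\ne0$. Now apply Lemma~\ref{lem:essential}(a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:band}]
Suppose that $\overline V$ contains no seam of type $\{3,5,6\}$. For $i=1,2$, let $E_i$ be the closure of the union of the essential components that contain a seam of type $\{i,5,6\}$. By Lemma~\ref{lem:essential}(c), all essential components lie in $E_1\cup E_2$.

We have $\diam E_i\le1$. Indeed, the distances between two seams of the same type in $\overline V$ are less than 2, hence at most 1 by Proposition~\ref{prop:bicycle}. By Property~\ref{pr:three} one of them is less than 1, so Lemma~\ref{lem:close} applies to the components containing these seams.

A set of diameter at most 1 cannot contain the ends of unit chords of two different vertical translates of $O$. Otherwise the ends would have longitudes $a,a+\beta_0$ and $a',a'+\beta_0$, where we may assume $0\le a'-a\le\beta_0$. The first and the last of these four points would be more than 1 apart.

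We may therefore shift $O$ slightly in the vertical direction so that neither $E_1$ nor $E_2$ contains the ends of a unit chord of $O$. Let $\beta_0$ and $\beta_1$ now denote the steps from the new $O$ to itself and to $O'$. For a small shift, $O\subset W$ and \eqref{eq:steps} still holds. Each nonempty set $E_i\cap O$ lies in an arc of longitudes
\[
[a_i,a_i+\ell_i],\qquad 0\le\ell_i<\beta_0,
\]
whose initial point belongs to $E_i$.

There are two regular points of $W$ at distance 1, and one of them has color 5 or 6. By Lemmas~\ref{lem:ball} and~\ref{lem:essential}(b), we may assume that $E_1\cap O\ne\emptyset$. Consider the points
\[
p\in O,\quad q\in O,\quad s\in O'\qquad\text{with longitudes}\qquad a_1,\quad a_1+\beta_0,\quad a_1+\beta_0+\beta_1.
\]
Then $\|p-q\|=\|q-s\|=1$. The point $p\in E_1$ is a limit of points of continua in $F_5\cap F_6$. By Lemma~\ref{lem:sphere}, $q$ is in the closure of the open set of points having neither color 5 nor color 6. So an arbitrarily small translation turns $(q,s)$ into a pair $(q',s')$ of regular points in which $q'$ has color 4. Then $s'$ has color 5 or 6.

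By Lemmas~\ref{lem:ball} and~\ref{lem:essential}(b), the set $E_1\cup E_2$ meets $O\cap B(s')$. Letting $s'\to s$, we find a point of $(E_1\cup E_2)\cap O$ with longitude
\[
b\in[a_1+\beta_0,\ a_1+\beta_0+2\beta_1]\subset(a_1+\ell_1,\ a_1+\pi).
\]
This point is not in $E_1$, so it is in $E_2$. Since $\ell_2<\beta_0$, it follows that $a_2-a_1\in(0,\pi)$ modulo $2\pi$. The same reasoning, started from $E_2$, gives $a_1-a_2\in(0,\pi)$ modulo $2\pi$. These two statements contradict each other.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that some layer has a proper 6-coloring. By Theorem~\ref{thm:open}, the layer $\R^2\times(-\varepsilon,\varepsilon)$ has an open 6-coloring for some $0<\varepsilon<1/100$. After renaming the colors, Proposition~\ref{prop:adjacent} gives points $x,y\in\Omega_0$ with $\|x-y\|<1$ on seams of types $\{1,2,3\}$ and $\{1,2,4\}$, respectively.

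Choose $\eta>0$ with $\|x-y\|+\eta<1$. By Proposition~\ref{prop:band}, there is a point $w$ on a seam of type $\{3,5,6\}$ with $\|w-x\|<1+\eta$. Then $\|w-y\|<2$, although the types $\{1,2,4\}$ and $\{3,5,6\}$ are disjoint. This contradicts Proposition~\ref{prop:complement}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Suppose that $\chi(\R^3)\le8$, and take an open 8-coloring of $\R^3$. By Lemma~\ref{lem:separator} there is a seam, say of type $\{1,2,3\}$. Let $\Sigma$ be a free sphere of one of its points, with radius close to 1.

Choose coordinates with the origin at the center of $\Sigma$ and the exceptional points on the equator. The part of the upper hemisphere above the square $[-0.6,0.6]^2$ has a neighborhood without the colors $1,2,3$. By Lemma~\ref{lem:separator}, this neighborhood contains a seam as close to $\Sigma$ as we wish, say of type $\{4,5,6\}$. A suitable free sphere of one of its points meets $\Sigma$ in a circle $O$ of radius close to $\sqrt3/2$. Outside a set $X$ of at most four points, $O$ has only the colors 7 and 8.

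The set $O\setminus X$ contains a closed arc of $80^\circ$. Its diameter exceeds 1, since $\sqrt3\sin40^\circ>1.1$. Take a connected open neighborhood of this arc so thin that it has only the colors 7 and 8, and that $S(p)$ meets $O$ in two points for each of its points $p$. Remove from it the circles $S(y)\cap S(y')$ for distinct $y,y'\in X$. The remaining open set $N$ is connected, and $\diam N>1$.

Every point of $N$ is at distance 1 from a point of $O\setminus X$. By Lemma~\ref{lem:sphere}, a continuum in $N\cap F_7\cap F_8$ would produce a point with no color, so this set is zero-dimensional. By Property~\ref{pr:dual}, its complement in $N$ is connected and dense in $N$. The complement consists of regular points and is therefore monochromatic. Its diameter exceeds 1, contrary to Lemma~\ref{lem:straddle}.
\end{proof}

\section{Conclusion}

By the de Bruijn--Erd\H{o}s theorem and Theorem~\ref{thm:main}, there are finite 7-chromatic unit distance graphs in $\R^3$ lying arbitrarily close to a plane. We have not settled the case of thickness zero, that is, whether $\chi(\R^2)=7$. In the plane, trichromatic points may be isolated. If four colors meet at a point $x$, an arc of the unit circle about $x$ may be a boundary between two of these same colors. The three-colored neighborhoods of circles on which Sections~\ref{sec:index}--\ref{sec:band} rest are then unavailable. The following problem is a natural intermediate step.

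\begin{question}
Does $\chi(\R^2\times\{0,\varepsilon\})=7$ hold for all sufficiently small $\varepsilon>0$?
\end{question}

In dimension three, it is known that $\chi(\R^3\times[0,\varepsilon]^6)\ge10$ \cite{CKSV}. Theorem~\ref{thm:space} comes within one color of this bound without any extra coordinates.

\begin{question}
Does every open coloring of $\R^3$ use at least 10 colors?
\end{question}

By Theorem~\ref{thm:open}, a positive answer would give $\chi(\R^3)\ge10$.

\end{document}
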